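\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbf E}
\renewcommand{\P}{\mathbf P}
\newcommand{\K}{\mathcal K}
\newcommand{\dee}{\mathrm d}
\newcommand{\ep}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\brak}[1]{\langle #1\rangle}
\newcommand{\kick}{\mathbf 1_{\mathrm{kick}}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Intermittency of two-dimensional turbulence with linear drag\\ in the vanishing viscosity limit}
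\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In 2000, Nam, Ott, Antonsen and Guzdar, and independently Bernard, predicted that linear drag gives the enstrophy cascade of two-dimensional turbulence a non-universal power spectrum. The same mechanism should make vorticity increments \emph{intermittent}, so that their moments cannot be described by a single scaling law. This has since been observed in simulations.

We prove a version of this prediction for the 2D Navier--Stokes equations on $\T^2$ with arbitrary positive drag, driven by a fixed smooth, white-in-time body force which may act on as few as four modes. The estimates are uniform as the viscosity vanishes. The structure functions of the vorticity obey power-law lower bounds with exponents sublinear in the order, while typical increments obey a power-law upper bound. It follows that along every sequence of scales tending to zero in a polynomial inertial range, some flatness factor is unbounded. For strong drag, all flatness factors of high enough order tend to infinity. We also show that the spectrum decays at most algebraically, however strong the drag. We do not identify the exponents.
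\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Two-dimensional flows in the laboratory and in the atmosphere lose momentum to their surroundings. The standard model of this effect is the Navier--Stokes system with linear (Ekman) drag. On $\T^2=\R^2/(2\pi\Z)^2$, the mean-zero vorticity $\omega_t$ solves
\begin{equation}\label{eq:NS}
\dee\omega_t+(u_t\cdot\nabla\omega_t+\alpha\omega_t-\nu\Delta\omega_t)\,\dee t=\dee W_t,
\qquad u_t=\K\omega_t:=\nabla^\perp\Delta^{-1}\omega_t .
\end{equation}
The drag $\alpha>0$ and the spatially smooth Wiener process $W_t$ are fixed, and the viscosity $\nu>0$ tends to zero.

Consider a statistically stationary solution. Choose $x$ uniformly in $\T^2$ and $y$ uniformly in the disc $|y|\le r$, independently of each other and of the fluid. The increment, the structure functions and the flatness factors at scale $r$ are
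\[
\delta_r\omega=\omega(x+y)-\omega(x),\qquad
S_p^\nu(r)=\E|\delta_r\omega|^p,\qquad
F_q^\nu(r)=\frac{S_q^\nu(r)^{1/q}}{S_2^\nu(r)^{1/2}} .
\]
If the small scales were statistically self-similar, every $F_q^\nu(r)$ would stay bounded throughout the inertial range. The failure of this property is called \emph{intermittency} \cite{Frisch}. For \eqref{eq:NS} it is predicted by the theory of Nam, Ott, Antonsen and Guzdar \cite{NOAG} and Bernard \cite{Bernard}, which parallels Chertkov's theory of decaying tracers \cite{Chertkov}. It was measured numerically in \cite{BCMV,TOAG}.

The mathematical theory of \eqref{eq:NS} at small viscosity has mostly addressed other questions. Constantin and Ramos \cite{CR} showed that drag suppresses anomalous enstrophy dissipation. Bessaih and Ferrario treated the stochastic case and constructed stationary measures at $\nu=0$ \cite{BF14,BF20}. Conditional flux laws were obtained in \cite{BCPW}. Intermittency is a theorem for the stochastic Burgers equation \cite{BK}, where it comes from shocks, and intermittent weak solutions of 3D Euler can be built by convex integration \cite{NV}. See \cite{Drivas} for a recent survey of rigorous results on turbulence. To our knowledge, intermittency had not been proved for stationary Navier--Stokes flows driven by a fixed smooth body force, and no power-law lower bound was known for the spectrum of \eqref{eq:NS}.

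\subsection{Review of the Lagrangian argument}

We recall the heuristic of \cite{Chertkov,NOAG,Bernard}; it is not used in the proofs. At $\nu=0$, the vorticity of a particle is the sum of the forcing it has received, and a contribution of age $\tau$ is discounted by $e^{-\alpha\tau}$. Two particles now at distance $r$ received nearly the same forcing for as long as they were close. If they separate at rate $\lambda$ backward in time, this period has length $\tau=\lambda^{-1}\log(1/r)$. Hence $|\delta_r\omega|\approx r^{\alpha/\lambda}$, or $|\delta_r\omega|\approx r$ if that is larger.

The rate $\lambda$ is random. If it takes a given value with probability about $e^{-\tau H(\lambda)}$, then
\begin{equation}\label{eq:heur}
S_p(r)\approx r^{\zeta_p},\qquad
\zeta_p=\min\Big\{p,\ \inf_{\lambda>0}\frac{\alpha p+H(\lambda)}{\lambda}\Big\}.
\end{equation}
Typical increments are governed by the typical rate. High moments are governed by rare episodes of fast stretching, and $\zeta_p/p\to0$ if $H$ is finite at arbitrarily large rates.

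\subsection{Going beyond passive scalars}

The argument above treats the vorticity as a passive scalar in a given smooth flow. In fact the vorticity determines the flow, and in general no Lipschitz bound on $u_t$ is known uniformly in $\nu$.

\subsubsection{Age and scale}

Our starting point is the proof of Batchelor's law by Bedrossian, Blumenthal and Punshon-Smith \cite{BBPS}. They write a stationary scalar as an integral over the ages of its injections. They then determine how long an injection needs to reach frequency $N$. A bound on the velocity gradient shows that it needs time at least $c\log N$, and mixing shows that time $C\log N$ is enough. Their scalar is passive and their viscosity is fixed. The same is true of later developments such as \cite{LM}, where the velocity is prescribed.

We apply this comparison of age and scale to the vorticity itself. Drag converts each bound on the age into a power law. The lower bound on the age holds with high probability, by an estimate in the style of Crippa and De Lellis \cite{CDL}, and it makes typical increments small. For the upper bound we have no mixing theorem. We show instead that, for every $h>0$, vorticity reaches scale $r$ within time $h\log(1/r)$ on an event whose probability is polynomial in $r$.

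\subsubsection{A saddle that survives the nonlinearity}

On this event the noise maintains a strong cellular flow for a time of order $\log(1/r)$, and a small seed of vorticity is compressed at its saddle point. The cellular flow is stable in $L^2$ by the energy--enstrophy argument of Arnold and Marchioro \cite{Arnold,Marchioro}. Denisov \cite{Denisov} and Zlato\v s \cite{Zlatos} used such saddles to produce small scales in the unforced Euler equations, under symmetries that pin the saddle. Noise destroys these symmetries, and $L^2$ stability does not preserve hyperbolicity at small scales.

Here the decomposition by age is used a second time. A contribution of age $\tau$ has amplitude $e^{-\alpha\tau}$ and occupies $O(1+\tau)$ octaves. Its velocity gradient is therefore $O((1+\tau)e^{-\alpha\tau})$, which is integrable in $\tau$. This device is related to Vishik's logarithmic estimate \cite{Vishik}. It keeps the velocity $C^1$-close to the cellular flow, uniformly in time, while the vorticity becomes rough. To maintain the cellular flow with degenerate noise we use the control method of Agrachev and Sarychev \cite{AS}.

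\subsection{Main results}

Let $\{e_k\}_{k\in\Z^2\setminus\{0\}}$ be the real Fourier basis, so that $e_k$ and $e_{-k}$ span $E_k=\operatorname{span}\{\cos k\cdot x,\sin k\cdot x\}$. Let $W_t=\sum_k q_ke_k\beta^k_t$, where the $\beta^k$ are independent Brownian motions. Throughout we impose the nondegeneracy condition of Hairer and Mattingly \cite{HM}.

\begin{assumption}\label{ass}
We have $\sum_k|k|^{2m}q_k^2<\infty$ for every $m$. The set $\mathcal Z=\{k:q_k\ne0\}$ is symmetric, generates the group $\Z^2$, and contains two vectors of different lengths.
\end{assumption}

An example is $\mathcal Z=\{\pm(1,0),\pm(1,1)\}$. The results hold for every stationary solution of \eqref{eq:NS}. The letter $K\geq 3$ denotes a universal constant, and we work in the inertial range $0<\nu\le r^K$. Other constants, and the meaning of ``small $r$'', may depend on $\alpha$ and $(q_k)$ but never on $\nu$.

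\subsubsection{Breakdown of self-similarity}

\begin{theorem}[Intermittency]\label{thm:main}
Let $\alpha>0$ be arbitrary.
\begin{itemize}
\item[(a)] There are $\gamma>0$ and $q_0$ such that for all $q\ge q_0$, all small $r$ and all $\nu\le r^K$,
\[
S_q^\nu(r)^{1/q}\ \ge\ r^{-\gamma}\operatorname{median}|\delta_r\omega| .
\]
\item[(b)] For all sequences $r_n\to0$ and $\nu_n\le r_n^K$ there is $q<\infty$ such that
\[
\limsup_{n\to\infty}F_q^{\nu_n}(r_n)=\infty .
\]
More precisely, let $\zeta=\liminf_n\log S_2^{\nu_n}(r_n)/\log r_n$, which lies in $[0,\infty)$. If $\zeta>0$, then $F_q^{\nu_n}(r_n)\ge\frac12r_n^{-\zeta/8}$ for all large $q$ and $n$. If $\zeta=0$, then $F_4^{\nu_n}(r_n)$ is already unbounded.
\item[(c)] There is a universal $C_*$ such that the following holds when
\begin{equation}\label{eq:strong}
\alpha^3\ge C_*\sum_k|k|^8q_k^2 .
\end{equation}
There are $c>0$ and $q_1$ such that $F_q^\nu(r)\ge c\,(\log\frac1r)^{1/4}$ for all $q\ge q_1$, all small $r$ and all $\nu\le r^K$.
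\end{itemize}
\end{theorem}

Since $\nu_n$ can be arbitrarily small, part (b) also covers the usual order of limits, with $\nu\to0$ first and $r\to0$ second.

\begin{remark}
Some nondegeneracy is necessary. If all forced wave vectors have the same length, the nonlinearity vanishes on their span. Then \eqref{eq:NS} has a smooth Gaussian stationary solution, and its flatness factors are bounded.
\end{remark}

\subsubsection{Power-law lower bounds}

The main work goes into the following estimate.

\begin{theorem}[Sublinear exponents]\label{thm:lower}
For every $h>0$ there are $C_h,r_h>0$ such that
\[
S_p^\nu(r)\ge r^{\,hp+C_h}\qquad\text{for all }p\ge1,\quad r\le r_h,\quad\nu\le r^K .
\]
\end{theorem}

Thus any inertial-range exponents satisfy $\zeta_p\le\inf_h(hp+C_h)=o(p)$, in agreement with \eqref{eq:heur}.

\begin{corollary}[Algebraic spectrum]
For every $\alpha>0$ there are $c,\xi>0$ such that
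\[
\sum_{|k|>N}\E|\hat\omega(k)|^2\ge cN^{-\xi}\qquad\text{for all large $N$ and all }\nu\le N^{-4K}.
\]
\end{corollary}

\begin{proof}
Take $h=1/8$, an even integer $p\ge8C_h$, and $r=N^{-4}$. Then $S_p^\nu(r)^{1/p}\ge N^{-1}$. Let $P_N$ be the projection onto $|k|_\infty\le N$, and let $g=\omega-P_N\omega$. Since $|\delta_rP_N\omega|\lesssim rN^2\norm\omega_{L^2}$, the moment bound \eqref{eq:moments} below gives $\E\norm g_{L^p}^p\gtrsim N^{-p}$. On the other hand,
\[
\big(\E\norm g_{L^p}^p\big)^2\le\E\norm g_{L^2}^2\ \E\norm g_{L^{2p-2}}^{2p-2}.
\]
The last factor is bounded, by \eqref{eq:moments} and the uniform boundedness of $P_N$ on $L^{2p-2}$. So we may take $\xi=2p$.
\end{proof}

\subsubsection{Typical increments}

\begin{theorem}\label{thm:upper}
For all small $r$, all $\nu\le r^K$ and all $h\in(0,1/8]$,
\begin{equation}\label{eq:typ}
\P(|\delta_r\omega|>r^h)\le C(h+r^h).
\end{equation}
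Under \eqref{eq:strong} there is a fixed $h>0$ such that, in the same range of $r$ and $\nu$,
\begin{equation}\label{eq:typstrong}
\P(|\delta_r\omega|>r^h)\le \frac{C}{\log(1/r)} .
\end{equation}
\end{theorem}

\subsection{Open problems in the enstrophy cascade with drag}

Our results establish intermittency, but they fall short of the full prediction \eqref{eq:heur} in three ways.
\begin{itemize}
\item \textbf{Values of the exponents.} We do not prove that the $\zeta_p$ exist, or relate them to finite-time Lyapunov exponents. We also have no power-law \emph{upper} bound on $S_2$, which is why Theorem \ref{thm:main}(b) has two cases.
\item \textbf{Low orders.} The order at which the flatness diverges is not explicit, because $C_h$ comes from a qualitative control argument. One expects $F_4$ to diverge when the drag is weak.
\item \textbf{The inertial range.} The physical range should extend to $\nu\approx r^2$. We have not tried to optimize $K$.
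\end{itemize}

\section{Preliminaries}

\subsection{The fluid model and standard estimates}

Replacing $(t,\omega)$ by $(\alpha t,\omega/\alpha)$ turns $(\alpha,\nu,q_k)$ into $(1,\nu/\alpha,\alpha^{-3/2}q_k)$. The resulting constants can be absorbed by adjusting $h$, adding one to $K$, and taking $r$ smaller. \emph{From now on $\alpha=1$.} Condition \eqref{eq:strong} then says that $\sigma^2:=\sum|k|^8q_k^2$ is below a universal threshold.

For $\nu>0$, stationary solutions exist and are almost surely smooth in space; see \cite{KS}. For even $m$, It\^o's formula shows that the drift of $\norm{\omega_t}_{L^m}^m$ is at most
\[
-m\norm{\omega_t}_{L^m}^m+C_m\norm{\omega_t}_{L^m}^{m-2}.
\]
Hence, uniformly in $\nu$,
\begin{equation}\label{eq:moments}
\E\norm\omega_{L^m}^m\lesssim_m1 .
\end{equation}

Write $B(g,g')=\K g\cdot\nabla g'$. We will use the damped Euler equation with a continuous forcing path $f$:
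\begin{equation}\label{eq:E}
\dee\tilde\omega_t+\big(B(\tilde\omega_t,\tilde\omega_t)+\tilde\omega_t\big)\dee t=\dee f_t,\qquad\tilde u_t=\K\tilde\omega_t .
\end{equation}
Subtracting $f$ reduces \eqref{eq:E} to the classical theory \cite{MB}. For $\tilde\omega_0\in H^4$ and $f\in C([0,T];H^5)$ there is a unique solution in $C([0,T];H^4)$. It is smooth in space when the data are. At smooth data, the solution map is continuous in these topologies.

We also use two standard bounds for mean-zero $g$. The first is $\norm{\K g}_{C^{1/2}}\lesssim\norm g_{L^4}$. The second is the logarithmic inequality: if $\norm g_{L^\infty}\le a$ and $\norm g_{C^{1/2}}\le aR$ with $R\ge1$, then
\begin{equation}\label{eq:log}
\norm{\nabla\K g}_{L^\infty}\lesssim a(1+\log R).
\end{equation}

\begin{lemma}[Contribution of a given age]\label{lem:age}
Let $u$ be divergence free, with $\lambda(t)=\norm{\nabla u_t}_{L^\infty}$ locally integrable, and let $\nu\ge0$. Let $\mathcal S_{t,s}$ be the solution operator of $\partial_t\theta+u\cdot\nabla\theta+\theta=\nu\Delta\theta$. For mean-zero $g$,
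\begin{align*}
\norm{\mathcal S_{t,s}g}_{L^\infty}&\le e^{-(t-s)}\norm g_{L^\infty},\\
\norm{\mathcal S_{t,s}g}_{C^{1/2}}&\le e^{-(t-s)}e^{\frac12\int_s^t\lambda}\norm g_{C^{1/2}},\\
\norm{\nabla\K\mathcal S_{t,s}g}_{L^\infty}&\lesssim e^{-(t-s)}\Big(1+\int_s^t\lambda\Big)\norm g_{C^{1/2}} .
\end{align*}
\end{lemma}

\begin{proof}
Let $\mathsf B$ be an auxiliary planar Brownian motion. The Feynman--Kac formula reads
\begin{equation}\label{eq:FK}
\mathcal S_{t,s}g(x)=e^{-(t-s)}\E_{\mathsf B}\,g(Y^x_{t-s}),\qquad
\dee Y^x_a=-u_{t-a}(Y^x_a)\,\dee a+\sqrt{2\nu}\,\dee\mathsf B_a,\quad Y_0^x=x.
\end{equation}
For each Brownian path, the map $x\mapsto Y^x_{t-s}$ preserves area and has Lipschitz constant at most $\exp\int_s^t\lambda$. This proves the first two bounds. The third follows from them and \eqref{eq:log}.
\end{proof}

\subsection{Fast controllability}

A \emph{control} is a piecewise linear path $f$, with $f_0=0$, in the span of finitely many $e_k$ with $k\in\mathcal Z$. Every control lies in the support of the law of $W$ on $C([0,T];H^5)$.

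The next lemma is the Agrachev--Sarychev theorem \cite{AS}, in the scaling form of \cite{GHM}. We include a proof because we also need the time integral of the solution to be small.

\begin{lemma}\label{lem:control}
Let $g_0,g_1$ be smooth and mean zero, and let $\ep>0$. There is a control on an interval $[0,\tau]$ with $0<\tau\le\ep$ such that the solution of \eqref{eq:E} starting at $g_0$ satisfies
\[
\norm{\tilde\omega_\tau-g_1}_{H^4}\le\ep,\qquad\int_0^\tau\norm{\tilde\omega_t}_{H^4}\,\dee t\le\ep .
\]
\end{lemma}

\begin{proof}
Call a smooth $g$ \emph{admissible} if the conclusion holds with $g_1=g_0+g$ for every $g_0$ and $\ep$. Admissibility is preserved by $H^4$ limits. It is preserved by sums, since controls can be concatenated. For $k\in\mathcal Z$, every $g\in E_k$ is admissible: take $f_t=tg/\tau$ and let $\tau\to0$.

We claim that if all real multiples of $g$ are admissible, then so is $-B(g,g)$. Consider the unforced solution starting at $g_0+Rg$, and write its value at time $s/R^2$ as $Rg+z_s$. Then $z_0=g_0$ and
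\[
\partial_sz=-B(g,g)-R^{-1}\big(B(g,z)+B(z,g)+g\big)-R^{-2}\big(B(z,z)+z\big).
\]
For large $R$, the energy estimate bounds $z$ in $H^5$ on $[0,1]$. Hence $z_1\to g_0-B(g,g)$ in $H^4$ as $R\to\infty$. The time integral of the $H^4$ norm of the solution over $[0,R^{-2}]$ is $O(R^{-1})$. Fix $R$ large. Now add $Rg$ by a sufficiently accurate control, wait for time $R^{-2}$, and add $-Rg$ by another. Continuity of the solution map proves the claim.

Suppose all elements of $E_j$ and $E_\ell$ are admissible, where $j$ and $\ell$ are not parallel and $|j|\ne|\ell|$. For $e\in E_j$ and $e'\in E_\ell$ we have $B(e+e',e+e')=B(e,e')+B(e',e)$. By the claim, all real multiples of this function are admissible. Moreover,
\[
B(e^{ij\cdot x},e^{i\ell\cdot x})+B(e^{i\ell\cdot x},e^{ij\cdot x})=(j^\perp\cdot\ell)\big(|j|^{-2}-|\ell|^{-2}\big)e^{i(j+\ell)\cdot x},
\]
so these functions span a space containing $E_{j+\ell}$.

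By \cite[Proposition 4.4 and Corollary 4.5]{HM}, if $\mathcal Z$ is symmetric, generates $\Z^2$ and contains vectors of two lengths, then repeated sums $j+\ell$ of this kind reach every element of $\Z^2\setminus\{0\}$. Thus all mean-zero trigonometric polynomials are admissible, and the lemma follows by density.
\end{proof}

\section{Proof of the lower bound}

This section proves Theorem \ref{thm:lower}. The core is a deterministic statement about \eqref{eq:E}. It gives a periodic forcing protocol which creates small scales at an arbitrarily large exponential rate, and which tolerates a fixed error in every period. The tolerance does not shrink with the number of periods, and this is what makes the probability polynomial in $r$.

\begin{proposition}\label{prop:det}
There are universal constants $A_0,C_1$ with the following property. For each $A\ge A_0$ there are numbers $\eta,\ep>0$, $L\in(1,2]$ and $n_0,C_A<\infty$, a smooth function $\omega_*$, and a control $\bar f$ on $[0,L]$, such that the following holds. Let $n\ge n_0$ and $T=nL$. Suppose $\tilde\omega$ solves \eqref{eq:E} on $[0,T]$ with
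\begin{equation}\label{eq:tube}
\norm{\tilde\omega_0-\omega_*}_{H^4}\le\ep,\qquad
\sup_{t\in[0,L]}\norm{f_{jL+t}-f_{jL}-\bar f_t}_{H^5}\le\ep\quad(0\le j<n).
\end{equation}
Then:
\begin{itemize}
\item[(a)] $\int_0^T\norm{\nabla\tilde u_t}_{L^\infty}\dee t\le C_1An$, \ $\norm{\tilde\omega_T}_{C^{1/2}}\le e^{C_1An}$, \ and $\sup_t\norm{\tilde\omega_t}_{L^2}\le C_A$;
\item[(b)] there are $x,x'\in\T^2$ with $|x-x'|\le e^{-An/4}$ and $|\tilde\omega_T(x)-\tilde\omega_T(x')|\ge\frac14\eta e^{-2n}$.
\end{itemize}
\end{proposition}

We prove this in Sections \ref{ss:cycle}--\ref{ss:saddle}, where all implicit constants are universal. Section \ref{ss:prob} transfers it to \eqref{eq:NS}.

\subsection{The reference cycle}\label{ss:cycle}

Let $\Omega=\cos x_1-\cos x_2$. Then $\Delta^{-1}\Omega=-\Omega$ and $\K\Omega=(\sin x_2,\sin x_1)$. In the coordinates
\[
z_1=(x_1-x_2)/\sqrt2,\qquad z_2=(x_1+x_2)/\sqrt2,
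\]
the linear part of this velocity at the origin is $(-z_1,z_2)$. Let $D=\{|z|_\infty\le\rho\}$. We choose parameters in the following order.
\begin{enumerate}
\item The constants $\rho\le1/2$ and $\kappa$ are small and universal. Then $A$ is large.
\item The \emph{seed} $\vartheta$ is smooth and mean zero, with $|\vartheta|\le1$. It equals $0$ on $D\cap\{z_1=0\}$ and $1$ on $D\cap\{z_1=\rho/2\}$. Its support is so thin that $A^3\norm\vartheta_{L^2}\ll\kappa^2$.
\item The amplitude $\eta$ satisfies $A\eta\norm\vartheta_{C^{1/2}}\ll1$.
\item The tolerance $\ep$ satisfies $A^4\ep\ll\kappa^2\eta$.
\end{enumerate}
Here $\ll$ means smaller by a sufficiently large universal factor. Set $\omega_*=A\Omega+\eta\vartheta$.

The cycle has two phases. In the \emph{free phase} $[0,1]$ we put $\bar f=0$ and $\bar\omega_t=Ae^{-t}\Omega$, which solves \eqref{eq:E}. In the \emph{kick phase} $[1,L]$, with $L-1\le\ep$, we use Lemma \ref{lem:control} to steer $\bar\omega$ to $A\Omega+e$, where $\norm e_{H^4}\le\ep$.

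Extend $\bar\omega$ from $[0,L)$ periodically, so that it jumps by $-e$ at each positive multiple of $L$. Extend $\bar f$ continuously with periodic increments. Write
\[
\bar u=\K\bar\omega,\qquad b(t)=\norm{\bar\omega_t}_{H^4},\qquad J_j=[jL,(j+1)L),
\]
and let $\kick$ be the indicator function of the kick phases. Then
\begin{equation}\label{eq:b}
b\lesssim A\ \text{ in the free phases},\qquad\int_{J_j}b\,\kick\,\dee t\le\ep .
\end{equation}

We collect the errors in
\[
Z_t=\int_0^te^{-(t-s)}\dee N_s,\qquad N_t=f_t-f_0-\bar f_t+\lfloor t/L\rfloor e .
\]
Integrating by parts on each cycle and using \eqref{eq:tube} gives $\norm{Z_t}_{H^4}\lesssim\ep$. The remainder $w=\tilde\omega-\bar\omega-Z$ is continuous in $H^4$. It satisfies $\norm{w_0-\eta\vartheta}_{H^4}\le\ep$ and
\begin{equation}\label{eq:w}
\partial_tw+\tilde u\cdot\nabla w+w=-G,
\end{equation}
where
\[
G=\K w\cdot\nabla\bar\omega+G_1,\qquad G_1=\tilde u\cdot\nabla Z+\K Z\cdot\nabla\bar\omega .
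\]
Both $G$ and $G_1$ have mean zero.

\subsection{Stability of the cycle}

\begin{lemma}\label{lem:stab}
For all $t\in[0,T]$ and $0\le j<n$,
\begin{equation}\label{eq:boot}
\norm{w_t}_{L^\infty}\le2\eta,\qquad\norm{\nabla\K w_t}_{L^\infty}\le1,
\end{equation}
and
\begin{equation}\label{eq:G}
\int_{J_j}\norm{G_t}_{C^{1/2}}\,\dee t\le\kappa\eta .
\end{equation}
\end{lemma}

\begin{proof}
The inequalities \eqref{eq:boot} hold strictly at $t=0$. We assume them on $[0,T']$ and improve them; all time intervals below are intersected with $[0,T']$. Since $\tilde u=\bar u+\K(w+Z)$, we get from \eqref{eq:b} and \eqref{eq:boot} that
\begin{equation}\label{eq:prelim}
\int_s^t\norm{\nabla\tilde u}_{L^\infty}\lesssim A(1+t-s),\qquad
\int_{J_j}\norm{G_1}_{C^{1/2}}\lesssim A\ep .
\end{equation}

\emph{Step 1: the $L^2$ bound.} Norms without a subscript are $L^2$ norms. Let $\phi=\Delta^{-1}w$ and $Q=\brak{w,w+\phi}$. The operator $1+\Delta^{-1}$ has symbol $1-|k|^{-2}\in[0,1]$, so
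\[
\norm{w+\phi}^2\le Q\le\norm w^2 .
\]
Put $\mathcal Lw=\bar u\cdot\nabla w+\K w\cdot\nabla\bar\omega$. Incompressibility and the identity $\K w\cdot\nabla\phi=0$ give
\begin{align*}
\tfrac12\tfrac{\dee}{\dee t}\norm w^2&=-\norm w^2-\brak{w,\mathcal Lw}-\brak{w,G_1},\\
\tfrac12\tfrac{\dee}{\dee t}Q&=-Q-\brak{w+\phi,\mathcal Lw}+\brak{\K Z\cdot\nabla\phi,w}-\brak{w+\phi,G_1}.
\end{align*}

In a free phase $\Delta^{-1}\bar\omega=-\bar\omega$, and therefore $\mathcal Lw=\bar u\cdot\nabla(w+\phi)$. It follows that $\brak{w+\phi,\mathcal Lw}=0$ and
\[
|\brak{w,\mathcal Lw}|=|\brak{\bar u\cdot\nabla\phi,w+\phi}|\le\sqrt2A\norm w\,Q^{1/2}\le\tfrac12\mathcal E,
\qquad\mathcal E:=\norm w^2+2A^2Q .
\]
In a kick phase, integration by parts shows that both pairings with $\mathcal Lw$ are $O(b\norm w^2)$. Altogether,
\[
\tfrac{\dee}{\dee t}\mathcal E^{1/2}\le\Big(-\tfrac12+CA^2(\ep+b\,\kick)\Big)\mathcal E^{1/2}+CA\norm{G_1}.
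\]
Since $A^2\ep\ll1$, the integral of the coefficient over $[s,t]$ is at most $1-(t-s)/4$. Summing over cycles and using \eqref{eq:prelim}, we find
\begin{equation}\label{eq:L2}
\norm{w_t}\lesssim A\eta\norm\vartheta+A^2\ep .
\end{equation}

\emph{Step 2: the source.} We have
\[
\norm{\K w\cdot\nabla\bar\omega}_{C^{1/2}}\lesssim b\norm w_{L^4}\le b\norm w_{L^2}^{1/2}\norm w_{L^\infty}^{1/2}.
\]
By \eqref{eq:b}, \eqref{eq:boot}, \eqref{eq:prelim} and \eqref{eq:L2},
\[
\int_{J_j}\norm G_{C^{1/2}}\lesssim\eta\Big(A^3\norm\vartheta_{L^2}+A^4\ep/\eta\Big)^{1/2}+A\ep .
\]
The choices of $\vartheta$ and $\ep$ give \eqref{eq:G}.

\emph{Step 3: summing over ages.} Let $\mathcal S$ be the operator of Lemma \ref{lem:age} with velocity $\tilde u$ and $\nu=0$. Then
\begin{equation}\label{eq:duh}
w_t=\mathcal S_{t,0}w_0-\int_0^t\mathcal S_{t,s}G_s\,\dee s .
\end{equation}
That lemma and \eqref{eq:G} give $\norm{w_t}_{L^\infty}\le\eta+C\ep+C\kappa\eta\le\frac32\eta$. Together with \eqref{eq:prelim}, they also give
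\begin{align*}
\norm{\nabla\K w_t}_{L^\infty}
&\lesssim A(1+t)e^{-t}\norm{w_0}_{C^{1/2}}+A\int_0^t(1+t-s)e^{-(t-s)}\norm{G_s}_{C^{1/2}}\,\dee s\\
&\lesssim A\eta\norm\vartheta_{C^{1/2}} .
\end{align*}
By the choice of $\eta$, this is at most $1/2$. Both bounds in \eqref{eq:boot} have improved, so they hold on $[0,T]$ by continuity.
\end{proof}

Proposition \ref{prop:det}(a) follows. The first bound is \eqref{eq:prelim}. The second comes from \eqref{eq:duh}, the H\"older estimate in Lemma \ref{lem:age}, and $\bar\omega_T=A\Omega$. The third holds because $\bar\omega$ is periodic and bounded.

\subsection{Creation of small scales}\label{ss:saddle}

Let $a(t)=Ae^{-(t-jL)}$ in the free phase of $J_j$, and let $a(t)=0$ in the kick phases. Put $I(t)=\int_0^ta$. Then $I(jL)\ge Aj/2$.

\begin{lemma}\label{lem:pair}
There are two trajectories $X,X'$ of $\tilde u$ which stay in $D$ during $[0,T]$, start on $\{z_1=0\}$ and $\{z_1=\rho/2\}$ respectively, and satisfy $|X_t-X'_t|\le e^{-I(t)/2}$.
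\end{lemma}

\begin{proof}
We use the Lyapunov--Perron method. On $D$, write $\tilde u=a(t)(-z_1,z_2)+R(t,z)$. By Lemma \ref{lem:stab}, $\norm{\K(w+Z)}_{C^1}\lesssim1$. Hence, in the maximum norm on $\R^2$, we have $|R|\le\rho\mu(t)$ and $\operatorname{Lip}R\le\mu(t)$, where
\[
\mu=C\big(\rho^2a+\rho^{-1}(1+b\,\kick)\big).
\]
In the free phases $1\lesssim a/A$. The kick phases have length at most $\ep$, and $I$ increases by at least $A/2$ between consecutive ones. With \eqref{eq:b}, this gives
\begin{equation}\label{eq:mu}
\sup_t\int_0^Te^{-|I(t)-I(s)|/2}\mu(s)\,\dee s\le C\big(\rho^2+\rho^{-1}(A^{-1}+\ep)\big)\le\tfrac12 .
\end{equation}

For $\varsigma\in\{0,\rho/2\}$ consider the system
\begin{align*}
z_1(t)&=e^{-I(t)}\varsigma+\int_0^te^{-(I(t)-I(s))}R_1(s,z(s))\,\dee s,\\
z_2(t)&=-\int_t^Te^{-(I(s)-I(t))}R_2(s,z(s))\,\dee s .
\end{align*}
By \eqref{eq:mu}, the right side is a contraction of $C([0,T];D)$ into itself. Its fixed point is a trajectory of $\tilde u$ with $z_1(0)=\varsigma$. Let $X,X'$ be the two fixed points, and let $M=\sup_te^{I(t)/2}|X_t-X'_t|_\infty$. Subtracting the two systems and using \eqref{eq:mu} again gives $M\le\rho/2+M/2$. Thus $M\le\rho\le1/2$.
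\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:det}(b)]
Integrate \eqref{eq:w} along the two trajectories:
\[
e^T\big(w_T(X'_T)-w_T(X_T)\big)=w_0(X'_0)-w_0(X_0)-\int_0^Te^t\big(G_t(X'_t)-G_t(X_t)\big)\dee t .
\]
By the choice of the seed, $w_0(X_0')-w_0(X_0)=\eta+O(\ep)$. On $J_j$ we have $|X_t-X'_t|\le e^{-Aj/4}$. So by \eqref{eq:G}, for $A\ge24$ the integral has absolute value at most
\[
\kappa\eta\sum_{j\ge0}e^{2(j+1)}e^{-Aj/8}\lesssim\kappa\eta .
\]
Hence $|w_T(X'_T)-w_T(X_T)|\ge\frac12\eta e^{-2n}$. The values of $\bar\omega_T+Z_T$ at the two points differ by $O(Ae^{-An/4})$. This is at most $\frac14\eta e^{-2n}$ once $n\ge n_0$.
\end{proof}

\subsection{Completing the proof of Theorem \ref{thm:lower}}\label{ss:prob}

We may assume $h\le1/2$. Fix $A\ge\max(A_0,20/h)$ and the objects given by Proposition \ref{prop:det}. Below, $C_A$ denotes constants depending on these choices and on $(q_k)$, and $r$ is small in terms of them. Put
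\begin{gather*}
K_1=10C_1+2,\qquad K_0=4K_1+10C_1+4,\\
n=\big\lceil\tfrac4A\log\tfrac2r\big\rceil,\qquad T_0=\big\lceil K_0\log\tfrac1r\big\rceil .
\end{gather*}
Then $e^{-An/4}\le r/2$ and $An\le5\log(1/r)$. Assume $\nu\le r^{K_0}$.

Let $\omega$ be a stationary solution of \eqref{eq:NS}. Let $\tilde\omega$ solve \eqref{eq:E} with the same noise $f=W$ and with $\tilde\omega_0=0$.

\emph{Step 1: the event.} We prescribe the noise in three consecutive stages, using a small $\delta>0$ which is independent of $r$.

In the \emph{quiet stage}, we require $\sup_{t\le1}\norm{W_{j+t}-W_j}_{H^5}\le\delta$ for $0\le j<T_0$. Then $Z'_t=\int_0^te^{-(t-s)}\dee W_s$ is $O(\delta)$ in $H^5$. The function $\theta=\tilde\omega-Z'$ satisfies
\[
\tfrac{\dee}{\dee t}\norm\theta_{H^4}\le-\norm\theta_{H^4}+C\big(\norm\theta_{H^4}+\norm{Z'}_{H^5}\big)^2 .
\]
For small $\delta$, it follows that $\norm{\tilde\omega_t}_{H^4}\lesssim\delta$ and $\norm{\nabla\tilde u_t}_{L^\infty}\le1/2$ on $[0,T_0]$.

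For the \emph{seeding stage}, Lemma \ref{lem:control} provides a fixed control steering $0$ to within $\ep/2$ of $\omega_*$. We require the increments of $W$ to stay within $\delta$ of this control in $H^5$. By continuity of the solution map, if $\delta$ is small then $\tilde\omega$ ends this stage within $\ep$ of $\omega_*$. During the stage, $\norm{\tilde\omega}_{H^4}\le C_A$.

In the \emph{stretching stage}, we require the noise to satisfy \eqref{eq:tube} for $n$ cycles. Let $T_1$ be the deterministic time at which this stage ends.

Finally, we require $\norm{u_0}_{L^2}^2\le M_0$. By \eqref{eq:moments}, we can choose $M_0$ independent of $\nu$ so that this has probability at least $1/2$.

These requirements concern the initial datum and the noise increments on disjoint intervals, so they are independent. Each of the $T_0+1+n$ requirements on the noise has probability at least some $\pi_A>0$, independent of $r$ and $\nu$. Their intersection $\mathcal G$ therefore satisfies
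\begin{equation}\label{eq:PG}
\P(\mathcal G)\ge\tfrac12\pi_A^{T_0+1+n}\ge r^{C_A}.
\end{equation}

\emph{Step 2: comparison with Navier--Stokes.} The noise cancels in the equation for $v=u-\tilde u$. The energy estimate gives
\[
\tfrac{\dee}{\dee t}\norm v_{L^2}^2\le2\big(\norm{\nabla\tilde u}_{L^\infty}-1\big)\norm v_{L^2}^2+\nu\norm{\tilde\omega}_{L^2}^2 .
\]
On $\mathcal G$ the coefficient is at most $-1$ during the quiet stage. Using Proposition \ref{prop:det}(a) for the last stage, we obtain
\begin{equation}\label{eq:v}
\norm{v_{T_1}}_{L^2}^2\le C_Ae^{2C_1An}\big(e^{-T_0}+\nu\big)\le C_Ar^{K_0-10C_1}=C_Ar^{4K_1+4}.
\end{equation}

\emph{Step 3: increments.} Work on $\mathcal G$, and let $x,x'$ be the points from Proposition \ref{prop:det}(b). Since $e^{-2n}\ge r^{10/A}\ge r^{h/2}$, we have
\[
|\tilde\omega_{T_1}(x)-\tilde\omega_{T_1}(x')|\ge\tfrac14\eta r^{h/2},\qquad
\norm{\tilde\omega_{T_1}}_{C^{1/2}}\le r^{-5C_1}.
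\]
Let $\chi,\chi'$ be standard nonnegative mollifiers of radius $\varrho=r^{K_1}$, centered at $x$ and $x'$. Averaging $\tilde\omega_{T_1}$ against either one changes its value by at most $r^{-5C_1}\varrho^{1/2}=r$. Also, by \eqref{eq:v},
\[
|\brak{\omega_{T_1}-\tilde\omega_{T_1},\chi-\chi'}|\lesssim\varrho^{-2}\norm{v_{T_1}}_{L^2}\le C_Ar^2 .
\]
Thus $|\brak{\omega_{T_1},\chi-\chi'}|\ge r^h$ for small $r$. Points in the two supports are at distance at most $r/2+2\varrho\le r$. Jensen's inequality now gives, for every $p\ge1$,
\begin{align*}
r^{hp}&\le\iint|\omega_{T_1}(z)-\omega_{T_1}(z')|^p\chi(z)\chi'(z')\,\dee z\,\dee z'\\
&\le C\varrho^{-4}\int_{\T^2}\int_{|y|\le r}|\omega_{T_1}(z+y)-\omega_{T_1}(z)|^p\,\dee y\,\dee z ,
\end{align*}
with $C$ independent of $p$. Taking expectations and using stationarity and \eqref{eq:PG}, we conclude that $S_p^\nu(r)\ge r^{hp+4K_1+C_A}$. This proves Theorem \ref{thm:lower}, with $K=K_0+1$ in the original variables. \qed

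\section{Upper bounds on typical increments}

This section proves Theorem \ref{thm:upper}. We now set
\[
Z_t=\int_0^te^{-(t-s)(1-\nu\Delta)}\dee W_s,\qquad G=u\cdot\nabla Z .
\]
All moments of $\norm{Z_t}_{H^4}$ are bounded uniformly in $t$ and $\nu$. With $\mathcal S$ the operator of Lemma \ref{lem:age} for the velocity $u$, we have the pathwise decomposition by age
\begin{equation}\label{eq:ages}
\omega_t=Z_t+\mathcal S_{t,0}\omega_0-\int_0^t\mathcal S_{t,s}G_s\,\dee s,
\qquad\norm{G_s}_{C^{1/2}}\lesssim\norm{\omega_s}_{L^4}\norm{Z_s}_{H^4}.
\end{equation}

\subsection{Arbitrary drag}

Lift all functions to $\R^2$. Let $g_t=(\mathcal M|\nabla u_t|^3)^{1/3}$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. Morrey's inequality gives
\begin{equation}\label{eq:morrey}
|u_t(x)-u_t(x')|\le Cg_t(x)|x-x'|\qquad\text{for all }x,x' .
\end{equation}
This one-sided variant of the estimate in \cite{CDL} was used for flows in \cite{CC}. The maximal and Calder\'on--Zygmund inequalities give $\norm{g_t}_{L^4}\lesssim\norm{\omega_t}_{L^4}$.

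Fix $T>0$. Let $Y^x$ be the backward trajectories \eqref{eq:FK} from time $T$, and let $X^x$ solve the same equation without the Brownian term. With $C$ from \eqref{eq:morrey}, define
\[
\Lambda(x)=C\int_0^Tg_{T-s}(X_s^x)\,\dee s .
\]
Recall that $x$ is uniformly distributed. Since the flow preserves area, \eqref{eq:moments} gives $\E\Lambda\lesssim T$. By \eqref{eq:morrey} and Gr\"onwall's inequality, for $|x'-x|\le r$ and $s\le T$,
\[
|Y_s^{x'}-X_s^x|\le e^{\Lambda(x)}\Big(r+\sqrt{2\nu}\sup_{a\le T}|\mathsf B_a|\Big).
\]
Apply this with $x'=x$ and with $x'=x+y$, and insert \eqref{eq:FK} in \eqref{eq:ages}. For $\nu\le r^2$ we get
\[
|\delta_r\omega_T|\lesssim\Xi\Big(e^{-T}+\big(r(1+T)e^{\Lambda}\big)^{1/2}\Big),
\]
where
\[
\Xi=\E_{\mathsf B}\big(|\omega_0(Y_T^x)|+|\omega_0(Y_T^{x+y})|\big)+\norm{\nabla Z_T}_{L^\infty}+\int_0^Te^{-(T-s)}\norm{G_s}_{C^{1/2}}\,\dee s .
\]
Area preservation and \eqref{eq:moments} give $\E\,\Xi\lesssim1$.

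Now take $T=2h\log(1/r)$ with $h\le1/8$. On the event $\Lambda\le\frac14\log(1/r)$ we have $|\delta_r\omega_T|\lesssim\Xi\,r^{2h}$. By stationarity and Markov's inequality,
\begin{equation}\label{eq:split}
\P(|\delta_r\omega|>r^h)\le Cr^h+\P\big(\Lambda>\tfrac14\log\tfrac1r\big).
\end{equation}
Since $\E\Lambda\lesssim T$, the last term is $O(h)$. This proves \eqref{eq:typ}.

\subsection{Strong drag}

When the drag is strong, summing over ages controls the Lipschitz norm of the velocity for typical noise as well.

\begin{lemma}\label{lem:lip}
There are universal $\sigma_0,C_2>0$ such that if $\sigma\le\sigma_0$, then for all $T\ge1$ and $\nu>0$,
\[
\P\Big(\int_0^T\norm{\nabla u_t}_{L^\infty}\dee t>C_2T\Big)\lesssim\frac1T .
\]
\end{lemma}

\begin{proof}
Let $\lambda(t)=\norm{\nabla u_t}_{L^\infty}$ and $\xi_t=\norm{\omega_t}_{L^4}^2+\norm{Z_t}_{H^4}^2$. The square of the $L^4$ norm has bounded second derivative. Hence It\^o's formula gives
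\[
\dee\xi\le(-2\xi+C\sigma^2)\,\dee t+\dee M,\qquad\dee\brak M\le C\sigma^2\xi\,\dee t,
\]
for a local martingale $M$. Define $m$ and $\ell$ by
\[
\dot m=-m+\xi,\quad m_0=\norm{\omega_0}_{C^{1/2}},\qquad
\dot\ell=-\ell+m\lambda,\quad\ell_0=0 .
\]
Explicitly,
\[
\ell_t=e^{-t}m_0\int_0^t\lambda+\int_0^te^{-(t-s)}\xi_s\Big(\int_s^t\lambda\Big)\dee s .
\]
So \eqref{eq:ages} and Lemma \ref{lem:age} give $\lambda\lesssim\xi^{1/2}+m+\ell$. It follows that $U=1+m+\ell$ satisfies
\[
\dot U=1-U+\xi+m\lambda\le1-U+C_0(m+\xi)U
\]
for a universal $C_0\ge1$.

Let $V=U\exp(2C_0(m+\xi))$, and note that $\lambda+\xi\lesssim V$. We have $\dee(m+\xi)\le(-m-\xi+C\sigma^2)\dee t+\dee M$. Hence, for $j\in\{1,3\}$,
\[
\dee V^j\le jV^j\Big(\frac1U-1-C_0(m+\xi)+C\sigma^2(1+\xi)\Big)\dee t+2jC_0V^j\,\dee M .
\]
Choose $\sigma_0$ so that $C\sigma_0^2\le1/4$. The bracket is then at most $U^{-1}-\frac34-\frac12(m+\xi)$. This is at most $-1/4$ unless both $U\le2$ and $m+\xi\le1$, in which case $V\lesssim1$. Therefore
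\begin{equation}\label{eq:V}
\dee V^j\le\big(C-\tfrac14V^j\big)\dee t+2jC_0V^j\,\dee M .
\end{equation}

Condition on $\omega_0$; then $V_0$ is a finite constant. The case $j=3$ and localization give $\E[V_t^3\mid\omega_0]\lesssim1+e^{-t/4}V_0^3$. The case $j=1$ gives
\[
\int_t^{t+T}\lambda\lesssim T+V_t+\Big|\int_t^{t+T}V\,\dee M\Big| .
\]
Since $V^2\xi\lesssim V^3$, the stochastic integral has conditional variance $O(T(1+e^{-t/4}V_0^3))$. By the inequalities of Markov and Chebyshev, for a universal $C_2$,
\[
\P\Big(\int_t^{t+T}\lambda>C_2T\Big)\le\E\min\Big\{1,\ \frac{C(1+e^{-t/4}V_0^3)}T\Big\}.
\]
The left side does not depend on $t$, by stationarity. Letting $t\to\infty$ proves the lemma by bounded convergence.
\end{proof}

Since $g_t\le\norm{\nabla u_t}_{L^\infty}$, Lemma \ref{lem:lip} gives $\P(\Lambda>C_3T)\lesssim1/T$ for a universal $C_3\ge1$. Taking $h=1/(8C_3)$ in \eqref{eq:split} proves \eqref{eq:typstrong}, and with it Theorem \ref{thm:upper}.

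\section{Proof of intermittency}

We now deduce Theorem \ref{thm:main}. Given $h>0$, apply Theorem \ref{thm:lower} with $h/4$ and set $q(h)=\max(4,4C_{h/4}/h)$. For small $r$ and $\nu\le r^K$,
\begin{equation}\label{eq:high}
S_q^\nu(r)^{1/q}\ge r^{h/2}\qquad\text{for all }q\ge q(h).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main}]
For (a), fix $h$ so small that $Ch\le1/4$ in \eqref{eq:typ}. For small $r$ the median of $|\delta_r\omega|$ is then at most $r^h$. By \eqref{eq:high}, we may take $\gamma=h/2$ and $q_0=q(h)$.

For the other two parts we use the Paley--Zygmund inequality
\[
\P\Big(|\delta_r\omega|>\tfrac12S_2^\nu(r)^{1/2}\Big)\ge\tfrac9{16}F_4^\nu(r)^{-4}.
\]
Together with \eqref{eq:high}, it gives two alternatives at each small scale:
\begin{align}
S_2^\nu(r)^{1/2}\le2r^h\quad&\Longrightarrow\quad F_q^\nu(r)\ge\tfrac12r^{-h/2}\ \text{ for all }q\ge q(h),\label{eq:alt1}\\
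S_2^\nu(r)^{1/2}>2r^h\quad&\Longrightarrow\quad F_4^\nu(r)^4\ge\frac{9}{16\,\P(|\delta_r\omega|>r^h)} .\label{eq:alt2}
\end{align}

For (c), take the value of $h$ in \eqref{eq:typstrong}. Since $F_q^\nu\ge F_4^\nu$ for $q\ge4$, both alternatives give $F_q^\nu(r)\gtrsim(\log\frac1r)^{1/4}$ for $q\ge q(h)$.

For (b), note that $\zeta\ge0$ by \eqref{eq:moments}, and $\zeta<\infty$ by Theorem \ref{thm:lower}. If $\zeta>0$, then \eqref{eq:alt1} applies with $h=\zeta/4$ for all large $n$, which gives the stated bound. If $\zeta=0$, then for every $h\in(0,1/8]$ the hypothesis of \eqref{eq:alt2} holds for infinitely many $n$. By \eqref{eq:typ},
\[
\limsup_{n\to\infty}F_4^{\nu_n}(r_n)^4\ge\frac{9}{16Ch}.
\]
Letting $h\to0$ completes the proof.
\end{proof}

\end{document}
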